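\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}

\title[The sharp exponent for destroying minimal foliations]
{The sharp smoothness exponent for the destruction of minimal foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider any monotone variational recurrence relation of finite range, with no
assumption of closeness to an integrable one, and let $\omega$ have irrationality
exponent $\sigma$. We prove that a minimal foliation of rotation number $\omega$ can
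be destroyed by an arbitrarily $C^k$-small trigonometric on-site potential whenever
$k<2\sigma$. Mramor and Rink required $1+2k(k+1)<\sigma$. By KAM theory the exponent
$2\sigma$ is optimal. In particular, every irrational rotation number is covered when
$k<4$. For $k=4$, destruction is always possible if and only if $\omega$ is not of
constant type.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting}
Fix $r\ge1$. A \emph{local potential} is a function $S\in C^2(\R^{r+1})$ such that
\begin{itemize}
\item[(H1)] $S(x_0+1,\dots,x_r+1)=S(x_0,\dots,x_r)$;
\item[(H2)] $\partial_a\partial_bS\le0$ for $a\ne b$, and
$\partial_a\partial_{a+1}S<0$ everywhere for at least one $a$.
\end{itemize}
After reindexing, these hypotheses follow from conditions A, B and D of Mramor and
Rink \cite{MR1}. The case $r=1$ contains the generating functions of exact
area-preserving twist maps.

For $x\in\R^\Z$ and finitely supported $\xi\in\R^\Z$ put
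\[
S_j(x)=S(x_j,\dots,x_{j+r}),\qquad
\cA(x;\xi)=\sum_{j\in\Z}\bigl(S_j(x+\xi)-S_j(x)\bigr).
\]
We call $x$ a \emph{minimizer} if $\cA(x;\xi)\ge0$ for all such $\xi$. Minimizers
solve the recurrence relation $\sum_j\partial_{x_i}S_j(x)=0$, $i\in\Z$.

A \emph{minimal foliation} is a strictly ordered family of minimizers, called leaves,
which is invariant under the translations $x\mapsto(x_{j+a}+b)_j$, $a,b\in\Z$, and in
which $x_0$ takes every real value. Equivalently, it is the family of orbits
$(f^j(y))_{j\in\Z}$ of a lift $f$ of an orientation-preserving circle homeomorphism,
all of whose orbits are minimizers. Its rotation number is that of $f$.

Let $\T=\R/\Z$. For $V\in C^2(\T)$ we write $S+V$ for the local potential
$S(x_0,\dots,x_r)+V(x_0)$. For non-integer $k$, $C^k$ denotes the H\"older space.
Throughout, $\omega$ is irrational, $\|\cdot\|$ is the distance to $\Z$, and
\[
\sigma(\omega)=\sup\{s:\ \|q\omega\|<q^{1-s}\text{ for infinitely many }q\ge 1\}
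\in[2,\infty]
\]
is the irrationality exponent. The number $\omega$ is of \emph{constant type} if
$\inf_{q\ge1}q\|q\omega\|>0$.

\subsection{Previous results}
\emph{Arbitrary systems.} Mather \cite{M88} proved that an invariant circle of any
twist map can be destroyed by a $C^\infty$-small perturbation if its rotation number
is Liouville. Forni \cite{Fo} obtained an analytic version for a smaller class of
numbers. For recurrence relations of finite range and integers $k\ge2$, Mramor and
Rink \cite{MR1} proved destruction by $C^k$-small perturbations when
\begin{equation}\label{eq:old}
\sigma(\omega)>1+2k(k+1).
\end{equation}
Following Mather, they place one bump in a gap created by another, which is why the
exponent is quadratic in $k$. Openness of the absence of a foliation was proved in
\cite{MR2}; see also Chen and Cheng \cite{CC}. I know of no improvement of
\eqref{eq:old} for this class of systems. All these destruction results concern a
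Lebesgue null set of rotation numbers.

\emph{The integrable system.} Much more is known for
$S^{\rm int}=\frac12(x_1-x_0)^2$. Herman \cite{H1} destroyed the circle of any given
rotation number by perturbations that are $C^k$-small for $k<4$. (We always count
derivatives of the potential; the map has one fewer.) Wang \cite{W1} gave a
variational proof, and the same construction works for $k<2\sigma(\omega)$. See
\cite{CW,W2,GLW,LW} for extensions and recent work. These constructions use an explicit
resonant model near the integrable system. In the other direction, the foliation of
$S^{\rm int}$ persists under $C^k$-small perturbations if $k>2\sigma(\omega)$
\cite{Sa}, and also if $k=4$ and $\omega$ is of constant type \cite{H2}.

\subsection{New results}
We show that the exponent of the integrable case holds for every system.

\begin{theorem}\label{thm:main}
Let $S$ be any local potential, $\omega$ irrational and $k\ge2$ real. Suppose that
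\begin{itemize}
\item[(a)] $\displaystyle\liminf_{q\to\infty}\ q^{k/2-1}(\log q)\,\|q\omega\|=0$, or
\item[(b)] $k=4$ and $\omega$ is not of constant type.
\end{itemize}
Then for every $\varepsilon>0$ there is a trigonometric polynomial $V$ with
$\|V\|_{C^k}<\varepsilon$ such that $S+V$ has no minimal foliation of rotation number
$\omega$. The set of $V\in C^k(\T)$ for which $S+V$ has no such foliation is open and
dense.
\end{theorem}

Condition (a) holds whenever $\sigma(\omega)>k/2$, and so for every irrational
$\omega$ when $k<4$. For comparison, \eqref{eq:old} asks for $\sigma(\omega)>13$,
$25$ and $41$ when $k=2$, $3$ and $4$.

Call $\omega$ \emph{$C^k$-destructible} if the conclusion of Theorem \ref{thm:main}
holds for every local potential.

\begin{corollary}\label{cor:sharp}
An irrational $\omega$ is $C^k$-destructible if $2\le k<2\sigma(\omega)$, and is not
if $k>2\sigma(\omega)$. It is $C^4$-destructible if and only if it is not of constant
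type.
\end{corollary}

The only case not decided here is $k=2\sigma(\omega)>4$ when (a) fails.

To my knowledge the theorem is also new for twist maps. If $S$ generates the twist map
$\mathcal F$, then $S+V$ generates $(x,y)\mapsto\mathcal F(x,y+V'(x))$. So for every
$\eta>0$, the invariant graphs of any given irrational rotation number of any exact
twist map can be removed by composing with an arbitrarily $C^{3-\eta}$-small analytic
shear. A $C^3$-small shear suffices if the rotation number is not of constant type.

The main theorems of \cite{MR1} are phrased in terms of gaps. A sequence is
\emph{Birkhoff} if its translates are totally ordered.

\begin{corollary}\label{cor:gap}
Assume in addition the standing coercivity hypotheses of \cite{MR1,MR2}, and let $V$
be as in Theorem \ref{thm:main}. There are $\delta>0$ and a nonempty open interval $I$
such that no Birkhoff minimizer of $S+V$ with rotation number within $\delta$ of
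$\omega$ has $x_0\in I$. In particular, the Aubry--Mather set of rotation number
$\omega$ is a Cantor set.
\end{corollary}

By \cite[Theorem 8.1]{MR1}, a further arbitrarily small perturbation removes the
Birkhoff minimizers in the gaps of this Cantor set. Thus both main theorems of
\cite{MR1} hold with \eqref{eq:old} replaced by $\sigma(\omega)>k/2$.

\subsection{Method}
We assume that a foliation exists for all small $V$, and deduce a Diophantine
inequality for $\omega$. A variational principle selects one $V$ for which the action
grows at least quadratically when the distribution of the particles is changed
(Section \ref{sec:select}). This gives an upper bound for the response of a block of
$L$ particles to a constant force (Section \ref{sec:upper}). On the other hand, the
foliation yields positive Jacobi fields whose logarithms oscillate by only
$O(\log L)$, on average, on such a block (Section \ref{sec:jacobi}). These make the
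response large (Section \ref{sec:lower}).

We use Percival's functional on hull functions, as in Mather \cite{M82}. The selection
of $V$ is in the spirit of Ma\~n\'e's use of convexity for generic potentials
\cite{Man} and of the smooth variational principle of Borwein and Preiss \cite{BP}.
The doubling of scales in Section \ref{sec:jacobi} was suggested by the avalanche
principle of Goldstein and Schlag \cite{GS}. No result of these papers is needed. The
proof of Theorem \ref{thm:main} uses only textbook facts.

\section{Preliminaries}

The letters $c,C$ denote positive constants that may change from line to line.

Let $S$ have a minimal foliation of rotation number $\omega$, given by $f$. Its leaves
satisfy $|x_{j+1}-x_j-\omega|\le1$. On sequences with $|x_{j+1}-x_j-\omega|\le3$ for
all $j$, the second derivatives of $S$ are bounded and uniformly continuous, by (H1).
On these sequences the symmetric matrix
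$H(x)_{jl}=\sum_i\partial_{x_j}\partial_{x_l}S_i(x)$ satisfies
\begin{equation}\label{eq:H}
|H_{jl}|\le C,\qquad H_{jl}=0\ \ (|j-l|>r),\qquad H_{jl}\le0\ \ (j\ne l),\qquad
H_{j,j+1}\le-c .
\end{equation}
The next two lemmas are standard in Aubry--Mather theory.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] Any two leaves satisfy $|y_{j\pm1}-x_{j\pm1}|\le C|y_j-x_j|$ for all $j$.
\item[(ii)] Let $x,y$ be leaves with $|y_0-x_0|\le1$, and let $j_1\le j_2$. Let $\xi$
equal $y-x$ on $[j_1,j_2]$ and $0$ elsewhere. Then
$\cA(x;\xi)\le C(\xi_{j_1}^2+\xi_{j_2}^2)$.
\item[(iii)] For any local potential $S$, the set of $V$ for which $S+V$ has a minimal
foliation of rotation number $\omega$ is closed in $C^2(\T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Say $w=y-x>0$. Subtracting the recurrence relations gives $\bar Hw=0$, where
$\bar H=\int_0^1H(x+sw)\,ds$ satisfies \eqref{eq:H}. Hence
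$cw_{j\pm1}\le\bar H_{jj}w_j\le Cw_j$.

(ii) The ordering gives $|y_j-x_j|\le1$ for all $j$. Put $\xi'=y-x-\xi$. Since $y$ is
a minimizer,
\[
\cA(x;\xi)\le\cA(x;\xi)+\cA(y;-\xi)
=\sum_j\bigl[S_j(x+\xi)+S_j(x+\xi')-S_j(x)-S_j(x+\xi+\xi')\bigr].
\]
The $j$th term is a mixed second difference. It is at most $C\max|\xi|\max|\xi'|$,
with the maxima taken over $[j,j+r]$. It therefore vanishes unless $[j,j+r]$ contains
$j_1$ or $j_2$, and (i) bounds the remaining terms.

(iii) Let $V_n\to V$ in $C^2$, with foliations given by $f_n$. The constants in
\eqref{eq:H} are uniform in $n$, so by (i) the $f_n$ are uniformly bi-Lipschitz. A
subsequence converges uniformly to a lift of a homeomorphism with rotation number
$\omega$. Its orbits are pointwise limits of minimizers of $S+V_n$, so they are
minimizers of $S+V$.
\end{proof}

Let $\cX$ be the set of Borel functions $g:\R\to\R$ for which $g(\theta)-\theta$ is
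bounded and $1$-periodic. These functions need not be monotone. Percival's functional
is
\[
P_S(g)=\int_0^1S\bigl(g(\theta),g(\theta+\omega),\dots,g(\theta+r\omega)\bigr)\,d\theta .
\]
By Poincar\'e's theorem there is a continuous nondecreasing $u\in\cX$ with
$u\circ f=u+\omega$. The function $h(\theta)=\max u^{-1}(\theta)$ lies in $\cX$, is
strictly increasing, and satisfies $h(\theta+\omega)=f(h(\theta))$. We call it a
\emph{hull function} of the foliation. We do not assume that it is continuous. The
sequences
\[
x(\theta)=\bigl(h(\theta+j\omega)\bigr)_{j\in\Z}
\]
are leaves. Note that
\begin{equation}\label{eq:mean}
\int_0^1\bigl(h(\theta+t)-h(\theta)\bigr)\,d\theta=t .
\end{equation}

\begin{lemma}\label{lem:hull}
\begin{enumerate}
\item[(i)] $P_S(h)\le P_S(g)$ for all $g\in\cX$.
\item[(ii)] Let $B\subset\T$ be a Borel set with $B\cap(B+j\omega)=\emptyset$ for
$0<j\le j_2-j_1+r$. Let $\xi(\theta)$, $\theta\in B$, be a bounded Borel family of
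sequences supported in $[j_1,j_2]$. Define $g\in\cX$ by
$(g-h)(\theta+j\omega)=\xi_j(\theta)$ for $\theta\in B$, $j_1\le j\le j_2$, and
$g-h=0$ elsewhere on $\T$. Then
\[
P_S(g)-P_S(h)=\int_B\cA\bigl(x(\theta);\xi(\theta)\bigr)\,d\theta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $\xi_j=(g-h)(\theta+j\omega)$ for $0\le j<N$ and $\xi_j=0$ otherwise.
Integrating $\cA(x(\theta);\xi)\ge0$ over $\theta$ gives
$N(P_S(g)-P_S(h))+O(1)\ge0$. Let $N\to\infty$.

(ii) The integrands of $P_S(g)$ and $P_S(h)$ differ only on the disjoint sets
$B+j\omega$, $j_1-r\le j\le j_2$. At $\theta+j\omega$, with $\theta\in B$, their
difference is $S_j(x(\theta)+\xi(\theta))-S_j(x(\theta))$.
\end{proof}

\subsection*{Reduction to a Diophantine inequality}
A \emph{weight} is a function $\kappa:[1,\infty)\to(0,\infty)$ such that
\begin{equation}\label{eq:weight}
\sum_{j\ge0}\kappa(2^j)<\infty,\qquad
\frac{\kappa(x)}{\kappa(y)}\le\max\Bigl(\frac xy,\frac yx\Bigr)^{1/2}.
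\end{equation}
Weights are bounded.

\begin{proposition}\label{prop:main}
Let $k\ge3$ and $\varepsilon>0$. Suppose that $S+V$ has a minimal foliation of
rotation number $\omega$ for every $V\in C^k(\T)$ with $\|V\|_{C^k}<\varepsilon$. Then
for every weight $\kappa$ there is $C$ such that, for all integers $q\ge1$,
\begin{align}
\kappa(q)&\le C\,q^{k-2}\|q\omega\|^2\log^2\|q\omega\|,\label{eq:A}\\
\kappa(q)^4&\le C\,q\|q\omega\|\qquad\text{if }k=4.\label{eq:B}
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}, given Proposition \ref{prop:main}]
By Dirichlet's theorem, (a) always holds for $k=3$. So in constructing $V$ we may
assume $k\ge3$.

Under (a), the right side of \eqref{eq:A} has lower limit $0$. Indeed, if
$\|q\omega\|\ge q^{-k}$, then $\log^2\|q\omega\|\le k^2\log^2q$. If
$\|q\omega\|<q^{-k}$, the right side is at most $Cq^{k-2}\|q\omega\|\le Cq^{-2}$.
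Under (b), the right side of \eqref{eq:B} has lower limit $0$. In either case choose
$q_i$ at which the relevant right side, without the factor $C$, is at most $32^{-i}$.
Then
\[
\kappa(x)=\sum_{i\ge1}2^{-i}\min(x/q_i,\,q_i/x)^{1/2}
\]
is a weight with $\kappa(q_i)\ge2^{-i}$. It violates \eqref{eq:A} or \eqref{eq:B} for
every $C$.

Hence there is $V\in C^k$ of norm less than $\varepsilon$ for which $S+V$ has no
foliation of rotation number $\omega$. The Fej\'er means of $V$ have no larger $C^k$
norm and converge to $V$ in $C^2$. By Lemma \ref{lem:basic}(iii) one of them has the
same property. That lemma also gives openness. Density follows by applying the result
to $S+V_0$ for arbitrary $V_0\in C^k$.
\end{proof}

In Sections \ref{sec:select}--\ref{sec:lower} we prove Proposition \ref{prop:main},
and we assume its hypothesis throughout. Fix a weight $\kappa$ and put
$\lambda(x)=\kappa(x)x^{2-k}$. Since $k\ge3$,
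\begin{equation}\label{eq:lambda}
(y/x)^{1/2}\le\lambda(x)/\lambda(y)\le(y/x)^{k-1}\qquad(1\le x\le y).
\end{equation}

\section{Selecting the perturbation}\label{sec:select}

Fix an even function $K\in C_c^\infty(-1,1)$ with $K\ge0$ and
$\sum_{n\in\Z}K(x+n)=1$. Let $G(x)=\int_x^{2x}K$. This function is smooth, supported
in $[-1,1]$ and not identically zero. With $K_j(x)=2^jK(2^jx)$ and
$G_j(x)=2^jG(2^jx)$ we have
\begin{equation}\label{eq:G}
G_j'=2^j(K_{j+1}-K_j).
\end{equation}
For $g\in\cX$ and $j\ge0$ define
\[
\rho_j^g(x)=\int_\R G_j\bigl(x-g(\theta)\bigr)\,d\theta .
\]
This is a Littlewood--Paley piece of the distribution of the particles. It is smooth
and $1$-periodic, and $\int_0^1|\rho_j^g|\le\|G\|_{L^1}$.

Let $F(z)=\sqrt{1+z^2}$ and $d_F(z',z)=F(z')-F(z)-F'(z)(z'-z)$. Then $|F'|\le1$.
Since $F''>0$, for every $Z$ there is $c_Z>0$ such that
\begin{equation}\label{eq:dF}
d_F(z',z)\ge c_Z\min\bigl(1,|z'-z|^2\bigr)\qquad(|z|\le Z,\ z'\in\R).
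\end{equation}
Put $\gamma_j=4^{-j}\lambda(2^j)=2^{-jk}\kappa(2^j)$, and define
\begin{gather*}
\Phi(g)=\sum_{j\ge0}\gamma_j\int_0^1F(\rho_j^g)\,dx,\qquad
\cD(\tilde g,g)=\sum_{j\ge0}\gamma_j\int_0^1d_F(\rho_j^{\tilde g},\rho_j^g)\,dx,\\
V_g(y)=-\sum_{j\ge0}\gamma_j\int_\R F'\bigl(\rho_j^g(x)\bigr)\,G_j(x-y)\,dx .
\end{gather*}
The function $V_g$ is $1$-periodic. The $n$th derivative of its $j$th term is bounded
by $\gamma_j2^{jn}\|G^{(n)}\|_{L^1}$. Interpolating if $k$ is not an integer, we get
$\|V_g\|_{C^k}\le C\sum_j\kappa(2^j)$, where $C$ depends only on $k$ and $G$. We may
multiply $\kappa$ by a small constant, so we assume that
$\|V_g\|_{C^k}<\varepsilon$ for every $g\in\cX$.

\begin{proposition}\label{prop:select}
There are $V\in C^k(\T)$ and a hull function $h$ of a minimal foliation of $S+V$ with
rotation number $\omega$ such that
\begin{equation}\label{eq:growth}
P_{S+V}(g)-P_{S+V}(h)\ge\cD(g,h)\qquad\text{for all }g\in\cX .
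\end{equation}
\end{proposition}

\begin{proof}
By Fubini's theorem and periodicity,
\[
\int_0^1V_g(\tilde g(\theta))\,d\theta
=-\sum_j\gamma_j\int_0^1F'(\rho_j^g)\,\rho_j^{\tilde g}\,dx .
\]
So the functional $\Psi=P_S-\Phi$ satisfies
\begin{equation}\label{eq:identity}
\Psi(\tilde g)-\Psi(g)=P_{S+V_g}(\tilde g)-P_{S+V_g}(g)-\cD(\tilde g,g).
\end{equation}
For $g\in\cX$, let $g^*$ be a hull function of a minimal foliation of $S+V_g$ with
rotation number $\omega$. It exists by hypothesis. Lemma \ref{lem:hull}(i) and
\eqref{eq:identity} give
\begin{equation}\label{eq:descent}
\Psi(g^*)\le\Psi(g)-\cD(g^*,g)\le\Psi(g).
\end{equation}

Adding an integer to $g$ does not change $\Psi(g)$. By Helly's theorem, the
nondecreasing $g\in\cX$ with $g(0)\in[0,1]$ form a sequentially compact set for
pointwise convergence. On this set $\Psi$ is sequentially continuous, by dominated
convergence. So some $g_0$ minimizes $\Psi$ among the nondecreasing elements of $\cX$.

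By \eqref{eq:descent}, $g_0$ minimizes $\Psi$ on all of $\cX$, so does $h=g_0^*$, and
$\cD(h,g_0)=0$. Therefore $\rho_j^h=\rho_j^{g_0}$ for all $j$, and $V_h=V_{g_0}$.
Take $V=V_h$. Then $h$ is a hull function for $S+V$, and \eqref{eq:growth} follows
from \eqref{eq:identity} and $\Psi(g)\ge\Psi(h)$.
\end{proof}

From now on we write $S$ for $S+V$ and $P$ for $P_{S+V}$. The symbols $f$, $h$,
$x(\theta)$, $\cA$ and $H$ refer to this potential and this foliation, and
$H_\theta=H(x(\theta))$. Constants may depend on these fixed data and on $k$ and
$\kappa$. Lebesgue measure on $\T$ is written $|\cdot|$.

\section{An upper bound for the response}\label{sec:upper}

We first estimate the cost of a one-sided displacement that avoids half of the circle.

\begin{lemma}\label{lem:gain}
Let $q\ge1$ be an integer. Let $g\in\cX$ satisfy $g\ge h$ or $g\le h$, and
$s:=\int_0^1|g-h|\le1/q$. Let $U\subset\T$ be a union of at most $q$ closed arcs with
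$|U|\le1/2$. Suppose that, whenever $g(\theta)\ne h(\theta)$, the segment between
these two points lies in $U$ modulo $1$. Then
\[
P(g)-P(h)\ge c\,\lambda(q)\,s^2 .
\]
\end{lemma}

\begin{proof}
We treat $g\ge h$; the other case differs by a sign. Let $\zeta(y)$ be the measure of
$\{\theta\in\R:h(\theta)\le y<g(\theta)\}$. Then $\zeta$ is $1$-periodic, vanishes
off $U$, and has integral $s$ over a period. In particular $K_0*\zeta\equiv s$. By
\eqref{eq:G},
\[
\rho_j^h-\rho_j^g=G_j'*\zeta=2^j(K_{j+1}-K_j)*\zeta .
\]
Choose $J$ with $8q\le2^J<16q$. Then $K_J*\zeta$ vanishes outside the
$2^{-J}$-neighbourhood of $U$, and this neighbourhood has measure at most $3/4$.

The function $\sup_j|\rho_j^h|$ is at most a constant times the Hardy--Littlewood
maximal function of the image of Lebesgue measure under $h$. That image has mass one
per period. By the weak type $(1,1)$ inequality, there is $Z$, depending only on $G$,
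such that $\sup_j|\rho_j^h|\le Z$ outside a subset of $\T$ of measure $1/8$.

So there is $\Omega\subset\T$ with $|\Omega|\ge1/8$ on which
\[
\sup_j|\rho_j^h|\le Z,\qquad s=\sum_{0\le j<J}2^{-j}(\rho_j^g-\rho_j^h).
\]
For each $x\in\Omega$ there is thus a $j<J$ with
$|\rho_j^g(x)-\rho_j^h(x)|\ge c\,2^j2^{-(J-j)/4}s$. As $2^js\le16$, \eqref{eq:dF} and
\eqref{eq:lambda} give, for this $j$,
\[
\gamma_j\,d_F\bigl(\rho_j^g(x),\rho_j^h(x)\bigr)
\ge c\,\lambda(2^j)2^{-(J-j)/2}s^2\ge c\,\lambda(2^J)s^2\ge c\,\lambda(q)s^2 .
\]
Integrate over $\Omega$ and use \eqref{eq:growth}.
\end{proof}

It follows that few leaves admit a cheap one-sided displacement.

\begin{lemma}\label{lem:weak}
Let $L\ge r$, $M$ and $q$ be positive integers with $L\|q\omega\|\le1/M$, and put
$\delta=1/(qM)$. Let $a,b>0$. Let $A\subset\T$ be Borel, and let $\xi(\theta)$,
$\theta\in A$, be a Borel family of sequences supported in $[-L,L]$. Suppose that for
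each $\theta\in A$:
\begin{itemize}
\item $x(\theta)+\xi(\theta)$ lies between $x(\theta)$ and $x(\theta+\delta)$, or
between $x(\theta-\delta)$ and $x(\theta)$;
\item $\sum_j|\xi_j(\theta)|\ge a$ and $\cA(x(\theta);\xi(\theta))\le b$.
\end{itemize}
Then
\[
|A|\le\frac{10}M+\frac{C\,LM\,b}{\lambda(q)\,a^2}.
\]
\end{lemma}

\begin{proof}
For each residue $i$ modulo $M$ define the following subsets of $\T$:
\[
E_i=\bigcup_{n\equiv i}\bigl[n\delta,(n+1)\delta\bigr),\qquad
U_i=\bigcup_{n\equiv i}\bigl[h((n-2)\delta),\,h((n+3)\delta)\bigr].
\]
The $E_i$ partition $\T$ into sets of measure $1/M$. Each $U_i$ is a union of $q$
arcs, and $\sum_i|U_i|\le5$ by telescoping. So $|U_i|>1/2$ for at most $10$ residues.
Discard the corresponding sets $E_i$ from $A$. This removes measure at most $10/M$.

For $|j|\le L$ the number $j\omega$ is within $L\|q\omega\|/q\le\delta$ of
$q^{-1}\Z$. Hence
\begin{equation}\label{eq:inU}
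[x_j(\theta-\delta),x_j(\theta+\delta)]\subset U_i\pmod 1
\qquad(\theta\in E_i,\ |j|\le L).
\end{equation}

There is a Borel colouring of $\T$ with $6L+1$ colours in which $\theta$ and
$\theta+j\omega$ have different colours for $0<|j|\le3L$. To construct it, cut $\T$
into finitely many arcs shorter than $\min_{0<j\le3L}\|j\omega\|$. Treat the arcs in
turn, and give each point the first colour not yet used on its $6L$ neighbours.

Partition what remains of $A$ according to the residue $i$, the colour, and the sign
of $\xi(\theta)$. There are at most $14LM$ classes. For each class $B$, Lemma
\ref{lem:hull}(ii) applies and yields a function $g$. By \eqref{eq:mean},
$a|B|\le\int_0^1|g-h|\le\delta\le 1/q$. By \eqref{eq:inU}, Lemma \ref{lem:gain}
applies with $U=U_i$, so
\[
b\,|B|\ge P(g)-P(h)\ge c\,\lambda(q)\,a^2|B|^2 .
\]
Thus $|B|\le Cb/(\lambda(q)a^2)$. Sum over the classes.
\end{proof}

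Define the \emph{response} $\chi_L(\theta)\in(0,\infty]$ by
\[
\frac1{\chi_L(\theta)}=\min\Bigl\{\langle H_\theta\xi,\xi\rangle:\ \xi\ge0,\
\sum_j\xi_j=1,\ \operatorname{supp}\xi\subset[-L,L]\Bigr\}.
\]
The minimum is nonnegative because $x(\theta)$ is a minimizer.

\begin{corollary}\label{cor:upper}
Let $L\ge r$, $M$ and $q$ be positive integers with $L\|q\omega\|\le1/M$. Then for
all $s>0$,
\[
|\{\chi_L>s\}|\le\frac{10}M+\frac{C\,LM}{\lambda(q)\,s}.
\]
\end{corollary}

\begin{proof}
Enumerate the vectors with rational entries that are admissible in the minimum. When
$\chi_L(\theta)>s$, let $\xi(\theta)$ be the first one with
$\langle H_\theta\xi,\xi\rangle<1/s$. Since $x(\theta)$ solves the recurrence
relation, Taylor's formula gives $\cA(x(\theta);a\xi(\theta))\le a^2/s$ for all small
$a>0$, uniformly in $\theta$. Apply Lemma \ref{lem:weak} to $a\xi(\theta)$, with
$b=a^2/s$, on the set where also $x(\theta)+a\xi(\theta)\le x(\theta+\delta)$. Because
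$h$ is strictly increasing, these sets increase to $\{\chi_L>s\}$ as $a\downarrow0$.
\end{proof}

We will use Dirichlet's theorem in the following form:
\begin{equation}\label{eq:dirichlet}
\text{for all integers $L,M\ge1$ there is $1\le q\le LM$ with $L\|q\omega\|\le1/M$.}
\end{equation}

\section{Jacobi fields with small oscillation}\label{sec:jacobi}

The first step is a polynomial lower bound for the increments of $h$. Here it is
essential that a leaf passes through every point.

\begin{lemma}\label{lem:holder}
Let $Q>r+1$ be the denominator of a continued fraction convergent of $\omega$. Then
$h(\beta+4/Q)-h(\beta)\ge c\,Q^{-k}$ for all $\beta\in\R$.
\end{lemma}

\begin{proof}
We use two standard properties of $Q$. First, $\|j\omega\|>1/(2Q)$ for $0<j<Q$.
Second, $|\omega-p/Q|<Q^{-2}$ for some $p$ prime to $Q$, so any $Q$ consecutive points
of an orbit of the rotation by $\omega$ meet every closed arc of length $3/Q$.

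Put $\eta=h(\beta+4/Q)-h(\beta)$ and $t=1/(2Q)$. By \eqref{eq:mean} there is $\alpha$
such that $I=[h(\alpha),h(\alpha+t)]$ has length $\ell\ge t$. Let
$B=[\alpha,\alpha+t]$.

Choose $j_-\le0<j_+$ with $j_+-j_-\le Q$ and
$\alpha+j_\pm\omega\in[\beta,\beta+3/Q]$ modulo $1$. The intervals $f^{j_\pm}(I)$
have length at most $\eta$. By removing at most $r+1$ sites from the ends of
$[j_-,j_+]$, we obtain $j_1\le0\le j_2$ with $j_2-j_1+r<Q$. By Lemma
\ref{lem:basic}(i), $f^{j_1}(I)$ and $f^{j_2}(I)$ have length at most $C\eta$.

For $y\in I$, define $g_y\in\cX$ by modifying $h$ as in Lemma \ref{lem:hull}(ii), so
that
\[
g_y(\theta+j\omega)=f^j(y)\qquad(\theta\in B,\ j_1\le j\le j_2).
\]
The sequence $(f^j(y))_j$ is a leaf. So \eqref{eq:growth} and Lemmas
\ref{lem:hull}(ii) and \ref{lem:basic}(ii) give
\begin{equation}\label{eq:collapse}
\cD(g_y,h)\le P(g_y)-P(h)\le C\,t\,\eta^2 .
\end{equation}

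The intervals $B+j\omega+n$, with $j_1\le j\le j_2$ and $n\in\Z$, are disjoint. On
each of them $g_y$ lies between the values of $h$ at the endpoints. Hence neither
$g_y(\theta)$ nor $h(\theta)$ lies in $I$ when $\theta\in\R\setminus B$. Choose $i$
with $\ell/8<2^{-i}\le\ell/4$. For $x$ in the middle half of $I$ we then have
\[
\rho_i^{g_y}(x)=t\,G_i(x-y),\qquad
|\rho_i^{g_y}(x)|,\ |\rho_i^h(x)|\le t\,2^i\|G\|_\infty\le8\|G\|_\infty .
\]
Let $y_0$ be an endpoint of $I$ and $y_1$ its midpoint. The middle half of $I$
contains the support of $G_i(\cdot-y_1)$, and $G_i(\cdot-y_0)$ vanishes on it. By
\eqref{eq:dF}, the triangle inequality and \eqref{eq:lambda},
\[
\cD(g_{y_0},h)+\cD(g_{y_1},h)\ge c\,\gamma_it^2\int_\R G_i^2
\ge c\,t^2\,2^{-i}\lambda(2^i)\ge c\,t^2\,2^{-ik}\ge c\,t^{k+2}.
\]
With \eqref{eq:collapse} this gives $\eta\ge c\,t^{(k+1)/2}\ge c\,Q^{-k}$.
\end{proof}

For $n\ge1$ put $W_n(\theta)=h(\theta+2^{-n})-h(\theta-2^{-n})$. This function is
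$1$-periodic in $\theta$ and decreasing in $n$. Given a large $Q$ as in the lemma,
choose the integer $R$ with $4^{-R-1}<2/Q\le4^{-R}$. Then $W_{2R}\ge c\,4^{-kR}$. So
there are arbitrarily large integers $R$ for which
\begin{equation}\label{eq:range}
2^{-3kR}\le W_n(\theta)\le1\qquad(\theta\in\T,\ R<n\le2R).
\end{equation}
Fix such an $R$. Choose $\theta\in\T$ and $n\in\{R+1,\dots,2R\}$ uniformly and
independently, and consider the bounded stationary sequence
\[
Y_j=\log W_n(\theta+j\omega).
\]
By Lemma \ref{lem:basic}(i), $|Y_{j+1}-Y_j|\le C$. All constants below are independent
of $R$.

\begin{lemma}\label{lem:osc}
For all integers $T\ge2$,
\[
m(T):=\E\Bigl[Y_0-\min_{0\le j\le T}Y_j\Bigr]\le C\log T .
\]
\end{lemma}

\begin{proof}
Put
\[
Z_T^-=Y_0-\min_{-T\le j\le0}Y_j,\qquad Z_T^+=Y_0-\min_{0\le j\le T}Y_j,\qquad
Z_T=\min(Z_T^-,Z_T^+).
\]
Thus $Z_T$ is large only if $Y$ has a high peak at $0$. By stationarity,
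$\E Z_T^\pm=m(T)$ and $\E\max(Z_T^-,Z_T^+)=m(2T)$. Therefore
\[
2m(T)=m(2T)+\E Z_T .
\]
For fixed $R$ the function $m$ is bounded, so iteration gives
$m(T)=\sum_{i\ge0}2^{-i-1}\E Z_{2^iT}$. It remains to prove that
\begin{equation}\label{eq:peak}
\E Z_T\le C\log T\qquad(T\ge2).
\end{equation}

We always have $Z_T\le CT$, which settles the case $T<r$. If $T^5>2^R$, then
\eqref{eq:range} gives $Z_T\le15k\log T$. So assume $T\ge r$ and $T^5\le2^R$. Call
$(\theta,n)$ a \emph{peak} if $Z_T>2k\log T$. Since $Z_T\le CT$, it suffices to show
that peaks have probability at most $C/T$.

\emph{Step 1: peaks of a given size.} For an integer $l\ge0$, let $A_l$ be the set of
$\theta$ for which there is $n\in(R,2R]$ such that $(\theta,n)$ is a peak and
$2^{-l-1}<W_n(\theta)\le2^{-l}$. For such a pair there are $-T\le j_1<0<j_2\le T$ with
\[
W_n(\theta+j_1\omega),\ W_n(\theta+j_2\omega)\le2^{-l}T^{-2k}.
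\]
One of the two leaves $y=x(\theta\pm2^{-n})$ has $|y_0-x_0(\theta)|\ge2^{-l-2}$. Let
$\xi(\theta)$ equal $y-x(\theta)$ on $[j_1,j_2]$ and $0$ elsewhere. There are finitely
many choices, so $\xi$ can be taken Borel. By Lemma \ref{lem:basic}(ii),
$\cA(x(\theta);\xi(\theta))\le C4^{-l}T^{-4k}$.

Apply Lemma \ref{lem:weak} with $L=T$, $M=T^2$, and $q\le T^3$ given by
\eqref{eq:dirichlet}. This is allowed because $2^{-n}\le T^{-5}\le1/(qM)$. Since
$\lambda(q)\ge cT^{-3(k-1)}$, we obtain
\begin{equation}\label{eq:Al}
|A_l|\le10\,T^{-2}+C\,T^{3}\,T^{3(k-1)}\,T^{-4k}\le C\,T^{-2}.
\end{equation}

\emph{Step 2: a given size rarely occurs at many scales.} Let
$d=\lceil\log_2T\rceil$. Call $(\theta,n)$ \emph{regular} if
$W_{n+d}(\theta)\le\frac12W_n(\theta)$. Write $t=2^{-n}$ and $s=2^{-n-d}\le t/2$. On
an interval $[\alpha,\alpha+t/2]$ we have
$W_n\ge\Delta:=h(\alpha+t)-h(\alpha-t/2)$, while
\[
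\int_\alpha^{\alpha+t/2}W_{n+d}
=\int_{-s}^s\bigl(h(\alpha+t/2+v)-h(\alpha+v)\bigr)\,dv\le2s\Delta .
\]
Summing over $2/t$ such intervals gives $\int_\T W_{n+d}/W_n\le4s/t\le4/T$. By
Markov's inequality, irregular pairs have probability at most $8/T$.

For given $\theta$ and $l$, at most $d$ regular pairs $(\theta,n)$ satisfy
$2^{-l-1}<W_n(\theta)\le2^{-l}$. Indeed, if $n$ is the smallest such index, then
$W_{n'}(\theta)\le2^{-l-1}$ for all $n'\ge n+d$. By \eqref{eq:range} only the values
$0\le l\le3kR$ occur. So by \eqref{eq:Al}, regular peaks have probability at most
\[
\frac dR\sum_{0\le l\le3kR}|A_l|\le\frac{Cd}{T^2}\le\frac CT .
\]
This proves \eqref{eq:peak}.
\end{proof}

We now let $R\to\infty$.

\begin{proposition}\label{prop:jacobi}
There is a random pair $(\theta,X)\in\T\times\R^\Z$, with $\theta$ uniformly
distributed, $X_0=0$ and $|X_{j+1}-X_j|\le C$, such that:
\begin{enumerate}
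\item[(i)] the increments $X_{j+1}-X_j$ form a stationary sequence with mean zero;
\item[(ii)] $\E[-\min_{0\le j\le T}X_j]\le C\log T$ for all $T\ge2$;
\item[(iii)] almost surely, $w=(e^{X_j})_j$ satisfies $H_\theta w=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each $R$ satisfying \eqref{eq:range}, put $X_j=Y_j-Y_0$. The pairs $(\theta,X)$
take values in a fixed compact subset of $\T\times\R^\Z$, with the product topology.
Take a weak limit of their laws along a sequence $R\to\infty$. All the assertions
except (iii) hold for each $R$ and pass to the limit.

For finite $R$, the vector $w$ is proportional to $x(\theta+2^{-n})-x(\theta-2^{-n})$.
So $\bar Hw=0$, where $\bar H$ is the average of $H$ along the segment joining these
two leaves. The leaf $x(\theta)$ lies between them, and
$\E\,W_n(\theta+j\omega)\le2^{-R}$ by \eqref{eq:mean}. By uniform continuity, each
entry of $\bar H-H_\theta$ tends to $0$ in probability. Hence
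$\E|(H_\theta w)_j|\to0$ for each $j$.

The function $(\theta,X)\mapsto|(H_\theta w)_j|$ is bounded. It is continuous except
at countably many values of $\theta$, because $h$ is monotone. These values form a
null set for the limit law. So its expectation under that law is $0$.
\end{proof}

\section{A lower bound for the response}\label{sec:lower}

Let $(\theta,X)$ and $w$ be as in Proposition \ref{prop:jacobi}. Note that $\E X_j=0$
for all $j$. For $L\ge2$ put
\[
\Sigma_j=w_0+\dots+w_j,\qquad
\Gamma_L=\min_{z\in\R}\sum_{0\le j<L}\frac{(z-\Sigma_j)^2}{w_j^2}>0 .
\]

\begin{lemma}\label{lem:lower}
Almost surely, $\chi_L(\theta)\ge c\,\Gamma_L$.
\end{lemma}

\begin{proof}
Let $z$ attain the minimum. Define $\phi_0=0$ and
$\phi_{j+1}-\phi_j=(z-\Sigma_j)/w_j^2$ for $0\le j<L$. The minimality of $z$ gives
$\phi_L=0$. The increments are first nonnegative and then nonpositive, so $\phi\ge0$.
Extend $\phi$ by zero, and let $\xi_j=w_j\phi_j$. Summation by parts gives
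\[
\sum_j\xi_j=\sum_{0\le j<L}(\phi_{j+1}-\phi_j)(z-\Sigma_j)=\Gamma_L .
\]
Using $H_\theta w=0$, then \eqref{eq:H} and the bounds on $w_{j+1}/w_j$, we get
\[
\langle H_\theta\xi,\xi\rangle
=-\frac12\sum_{j,l}(H_\theta)_{jl}\,w_jw_l(\phi_j-\phi_l)^2
\le C\sum_jw_j^2(\phi_{j+1}-\phi_j)^2=C\,\Gamma_L .
\]
Use $\xi/\Gamma_L$ in the definition of $\chi_L$.
\end{proof}

\subsection{Proof of \eqref{eq:A}}
By Proposition \ref{prop:jacobi}(ii) there is a positive integer $N\le C\log L$ such
that each of the nonnegative variables $X_j-\min_{0\le i<L}X_i$, $0\le j<L$, has
expectation at most $N/4$. With probability at least $1/2$ their average is at most
$N/2$. In that event at least $L/2$ of them are at most $N$. Divide the corresponding
indices $j$ into $N$ classes, of sizes $n_1,\dots,n_N$, so that $X_j$ varies by at
most $1$ in each class.

Consider a class of size $n\ge 1$, and let $w_*$ be the least value of $w_j$ in it. For
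$j$ in the class, the numbers $\Sigma_j$ are at mutual distance at least $w_*$, and
$w_j\le ew_*$. So for any $z$ the class contributes at least $e^{-2}(n^3-n)/12$ to the
sum defining $\Gamma_L$. Since $\sum n_i^3\ge(L/2)^3/N^2$ and $\sum n_i\le L$, Lemma
\ref{lem:lower} gives
\[
\bigl|\{\chi_L>c\,L^3/\log^2L\}\bigr|\ge\tfrac12\qquad\text{for all large }L .
\]

Now let $\|q\omega\|$ be small. Apply Corollary \ref{cor:upper} with $M=40$ and
$L=\lfloor1/(40\|q\omega\|)\rfloor$:
\[
\frac12\le\frac14+\frac{C\log^2L}{\lambda(q)\,L^2}.
\]
Hence $\kappa(q)q^{2-k}=\lambda(q)\le C\|q\omega\|^2\log^2\|q\omega\|$, which is
\eqref{eq:A}. When $\|q\omega\|$ is bounded below, \eqref{eq:A} holds because $\kappa$
is bounded. \qed

\subsection{Proof of \eqref{eq:B}}
Now $k=4$, so $\lambda(x)=\kappa(x)x^{-2}$. We remove the logarithm by repeating the
argument of Lemma \ref{lem:osc} with averages in place of minima.

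\emph{Step 1: upper bounds.} Let $L\ge r$. Let either $N=L$, or $N=q$ for an integer
$q\ge1$ with $L^2\|q\omega\|\le q$. We claim that
\begin{equation}\label{eq:Elog}
\E\log\chi_L\le\log\bigl(L/\lambda(N)\bigr)+C .
\end{equation}
For each integer $M\ge1$ there is $1\le q'\le NM^2$ with $L\|q'\omega\|\le1/M$. If
$M\ge L/N$, this follows from \eqref{eq:dirichlet}. Otherwise we are in the second
case, and $q'=q$ works. By \eqref{eq:lambda}, $\lambda(q')\ge M^{-6}\lambda(N)$. So
Corollary \ref{cor:upper} gives
\[
\bigl|\{\chi_L>M^8L/\lambda(N)\}\bigr|\le C/M\qquad(M\ge1),
\]
and \eqref{eq:Elog} follows by integration.

For integers $T\ge r+1$ put $\tau(T)=\E\log(\chi_{3T}/T^3)$. By \eqref{eq:weight},
the two cases of \eqref{eq:Elog} give
\begin{align}
\tau(T)&\le C-\log\kappa(T),\label{eq:tau1}\\
\tau(T)&\le C+\log\frac{q^2}{T^2\kappa(q)}\qquad
\text{if }9T^2\|q\omega\|\le q.\label{eq:tau2}
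\end{align}

\emph{Step 2: a lower bound.} Put
\[
\Lambda=\log\Bigl(\frac1T\sum_{0\le j<T}w_j^{-2}\Bigr),\qquad
\Lambda'=\log\Bigl(\frac1T\sum_{2T\le j<3T}w_j^{-2}\Bigr),\qquad
\psi(T)=\E\Lambda .
\]
By Proposition \ref{prop:jacobi}(i), $\E\Lambda'=\psi(T)$. By Jensen's inequality and
Proposition \ref{prop:jacobi}(ii), $0\le\psi(T)\le C\log T$. From the definitions,
\[
\E\max(\Lambda,\Lambda')\le\psi(3T)+\log3 .
\]

Let $\Delta=\sum_{T\le j<2T}w_j$. By Jensen's inequality, $\E\log\Delta\ge\log T$.
For any $z$, the inequality $|z-\Sigma_j|\ge\Delta/2$ holds either for all
$0\le j<T$ or for all $2T\le j<3T$. Therefore
$\Gamma_{3T}\ge\frac14\Delta^2\,T\,e^{\min(\Lambda,\Lambda')}$, and Lemma
\ref{lem:lower} gives
\[
\E\min(\Lambda,\Lambda')\le\tau(T)+C .
\]
Adding the last two displayed inequalities, we obtain
\begin{equation}\label{eq:rec}
2\psi(T)\le\psi(3T)+\tau(T)+C .
\end{equation}
We have $2^{-i}\psi(3^iT)\to0$ and $\kappa(3^iT)\ge3^{-i/2}\kappa(T)$. Iterating
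\eqref{eq:rec} and using \eqref{eq:tau1} therefore gives
\[
\psi(T)\le\sum_{i\ge0}2^{-i-1}\bigl(C-\log\kappa(3^iT)\bigr)\le C-\log\kappa(T).
\]
Insert this bound for $\psi(3T)$ in \eqref{eq:rec}, and use $\psi(T)\ge0$. The result
is
\begin{equation}\label{eq:tau3}
\tau(T)\ge\log\kappa(T)-C .
\end{equation}

\emph{Step 3: comparison.} As $\kappa$ is bounded, we may assume that $q\|q\omega\|$
is small. Then $T=\lfloor\frac13(q/\|q\omega\|)^{1/2}\rfloor$ is at least
$\max(q,r+1)$. By \eqref{eq:tau2} and \eqref{eq:tau3},
$\kappa(q)\kappa(T)\le C(q/T)^2$. Since $\kappa(T)\ge(q/T)\kappa(q)$, we conclude that
\[
\kappa(q)^2\le C\,q/T\le C\,(q\|q\omega\|)^{1/2}.
\]
This is \eqref{eq:B}. The proofs of Proposition \ref{prop:main} and Theorem
\ref{thm:main} are complete. \qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
The positive assertions follow from Theorem \ref{thm:main}. For the negative ones take
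$S=S^{\rm int}$. Then $S+V$ generates the map
\[
\mathcal F_V(x,y)=\bigl(x+y+V'(x),\ y+V'(x)\bigr).
\]
The orbits on an invariant graph of a twist map are minimizers \cite{MF}, so they form
a minimal foliation.

Herman \cite{H2} proved that if $\omega$ is of constant type, $V$ is smooth and
$\|V'\|_{C^3}$ is small enough, then $\mathcal F_V$ has an invariant graph of rotation
number $\omega$. (The result is also stated in this form in \cite[\S1]{GLW}.) So such
an $\omega$ is not $C^4$-destructible.

Now let $k>2\sigma(\omega)$, and choose $\nu$ with $\sigma(\omega)-1<\nu<k/2-1$. Then
$\nu>1$, $k>2\nu+2$, and $|n\cdot(\omega,1)|\ge c|n|^{-\nu}$ for all
$n\in\Z^2\setminus\{0\}$. Under these conditions the KAM theorem \cite{Sa} says the
following. A nondegenerate invariant torus with frequency $(\omega,1)$ of an analytic
integrable Hamiltonian persists under $C^k$-small perturbations, as a graph over
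$\T^2$ with the same frequency.

To apply it, take $b\in C_c^\infty(0,1)$ with integral $1$, and put
\[
\mathcal H(x,y,t)=\tfrac12y^2-b(t)V(x-ty)\qquad(0\le t\le1),
\]
extended periodically in $t$. For $0\le t\le1$ the quantity $x-ty$ is constant along
the flow, so the time-one map is $\mathcal F_V$. Let $E$ be conjugate to $t$. On
bounded sets, the autonomous Hamiltonian $\exp(\mathcal H+E)$ is $C^k$-close to
$\exp(y^2/2+E)$ when $\|V\|_{C^k}$ is small. At $(y,E)=(\omega,-\omega^2/2)$ the
latter has gradient $(\omega,1)$ and Hessian determinant $1$, so the KAM theorem
applies.

On the resulting torus, $\dot t=\exp(\mathcal H+E)$ is constant along orbits and has
mean $1$. So the flow there is that of $\mathcal H$. The section $t=0$ is an invariant
graph of $\mathcal F_V$ with rotation number $\omega$. Hence $\omega$ is not
$C^k$-destructible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
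Under the coercivity hypotheses, the Birkhoff minimizers of irrational rotation number
$\omega$ form a nonempty, strictly ordered, translation-invariant set. Its recurrent
part, the Aubry--Mather set, is either connected or a Cantor set. See Bangert
\cite{Ba} and \cite[\S2]{MR2}. Since $S+V$ has no minimal foliation of rotation number
$\omega$, some $y\in\R$ is not the value $x_0$ of any of these minimizers. In
particular the Aubry--Mather set is not connected.

Suppose there were Birkhoff minimizers $x^n$ with rotation numbers $\omega_n\to\omega$
and $x_0^n\to y$. Birkhoff sequences satisfy $|x_j^n-x_0^n-j\omega_n|\le1$. So a
subsequence would converge pointwise to a Birkhoff minimizer with rotation number
$\omega$ and $x_0=y$. This contradiction gives $\delta$ and an interval $I\ni y$.
\end{proof}

\end{document}
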